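# The Optimal Depth of Monotone Majority Circuits for Weighted Thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the depth that monotone circuits of majority gates need in order to simulate one monotone weighted threshold gate. For $n$ variables and polynomial size, the answer is $(1+o(1))\log n/\log\log n$. The best published bounds were $\Omega(\sqrt{\log n})$, due to Chen, Oliveira and Servedio (2017), and $O(\log n)$, due to Beimel and Weinreb (2006). Our result extends to every size bound $S$ between a fixed polynomial and $\exp(n^{o(1)})$, where the optimal depth is $(1+o(1))\log n/\log\log S$. The lower bound follows from a size bound of $\exp(\Omega(N^{1/d}))$ for adding $O(d)$ numbers of $N$ bits in depth $d$, in which the hidden constant does not depend on $d$.

## 1 Introduction

Threshold gates are a basic object in circuit complexity, learning theory, voting and secret sharing. Their integer weights may have to be exponentially large, and a long line of work asks what it costs to replace them by gates with small weights.

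We recall the relevant notions.

**Definition 1.1 (Monotone majority circuits).** A *monotone threshold function* has the form $f(z)=[\,w\cdot z\ge T\,]$ for $z\in\{0,1\}^n$, with nonnegative weights $w_i$. A *monotone majority circuit* takes variables and constants as inputs, and all its gates have the form $[\,g_1+\dots+g_m\ge\theta\,]$ for an integer $\theta$. A gate may read the same input several times. The *size* of the circuit is its number of wires.

Such gates include AND and OR, and they can carry any nonnegative integer weights at a cost equal to the total weight.

If negations are allowed, large weights add little power. Siu and Bruck (1991) simulated any threshold gate by a majority circuit of constant depth and polynomial size. Goldmann, Håstad and Razborov (1992) achieved depth two. These simulations use negations even when the simulated gate is monotone, and Goldmann and Karpinski (1993) asked whether this can be avoided.

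**Monotone Simulation.** Let $D(n,S)$ be the least $d$ such that every monotone threshold function of $n$ variables has a monotone majority circuit of depth at most $d$ and size at most $S$. The standard test case is addition. The function $U_{k,N}$ takes $k$ numbers of $N$ bits each and outputs $1$ if their sum is at least $2^N$.

Hofmeister (1992) proved an exponential lower bound for $U_{2,N}$ in depth two. Chen, Oliveira and Servedio (2017) ruled out every constant depth, by showing that depth-$d$ circuits for $U_{d,N}$ have size
$$\exp\big(N^{1/d}/2^{O(d)}\big)$$
for $d$ up to a small multiple of $\sqrt{\log N}$. The factor $2^{O(d)}$ makes this bound trivial at larger depths. In the other direction, Beimel and Weinreb (2006) built monotone circuits of polynomial size and logarithmic depth for all monotone threshold functions. For polynomial $S$, these results leave the gap
$$\Omega(\sqrt{\log n})\ \le\ D(n,S)\ \le\ O(\log n).$$

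**Our Contributions.** We close this gap, including the leading constant.

**Theorem 1.2.** *There is an absolute constant $c$ such that, whenever $n^c\le S\le \exp(n^{o(1)})$,*
$$D(n,S)=(1+o(1))\,\frac{\log n}{\log\log S}.$$

Specifically, we

- prove (Section 3) that depth-$d$ circuits for $U_{8d+3,N}$ have size $\exp(\Omega(N^{1/d}))$ for every $d$, with an absolute constant. The bound restricts only the fan-in, and it also holds for randomized circuits.
- construct (Section 4) circuits of matching depth for every monotone threshold function. Apart from a constant number of bottom layers, they use only AND and OR gates.

**Proof Overview.** The lower bound removes one layer of the circuit at a time. Replacing a majority gate by a random one of its inputs can halve the probability of success. If this happens in every layer, it costs a factor $2^{\Theta(d)}$.

We avoid this loss by maintaining a *random* circuit that has small error on *every* hard input. When we remove its top gate, the success probability may drop to $3/8$, but the error in the other direction becomes tiny, regardless of the error we started with. An OR or an AND of six independent copies is therefore accurate again. This new gate has constant fan-in, so removing it costs only a constant factor in the input length, and almost nothing in accuracy. After the two steps, one layer is gone and the error is back at its initial value.

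For the upper bound, we sort the variables by weight. Two players hold a yes-input and a no-input, and look for a position where their prefix counts stop being equal. Comparing two counts exactly takes $\log n$ bits, which allows only a constant number of comparisons per round. Instead, the players round the counts to a mesh proportional to the gap between them and reduce the result modulo a small number. They can then compare almost $\log S$ positions per round. Rounding can mislead the search, but each time it does, the gap becomes much smaller and the mesh is refined with it. This can happen only a few times.

**Related Work.** Our hard instances adapt those of Chen, Oliveira and Servedio (2017), which extend Hofmeister's (1992). The recursive division into sections is theirs, as is the idea of finding a section that small weights cannot single out. The new ingredients are the worst-case invariant and the step that resets the error. The general plan resembles round elimination (Miltersen et al., 1998). Yao (1989) and Håstad and Goldmann (1991) proved depth hierarchies for monotone threshold circuits, but their hard functions are not threshold functions.

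Chen, Oliveira and Servedio also gave depth-$d$ circuits of size $2^{6(N^{1/d}\log k+\log N)}$ for $U_{k,N}$, for $k,d,N\ge2$. Simulating an arbitrary threshold function takes $k=\Theta(n)$, and this bound is then polynomial only for $d=\Omega(\log n)$.

Our upper bound uses the games of Karchmer and Wigderson (1990) and a variant of the fork problem of Grigni and Sipser (1995). Searching with unreliable comparisons, then checking and backing up, is familiar from Feige et al. (1994). Rescaling a mesh together with its window, and computing modulo that window, is a device used for numerical convolution by Ghazi et al. (2022).

## 2 Preliminaries

We write $\log$ for the base-two logarithm and $[E]$ for the indicator of a condition $E$. A *restriction* of a function fixes some of its variables.

### 2.1 Threshold Functions on a Slice

We use the following simulation.

**Theorem 2.1 (Goldmann, Håstad and Razborov, 1992).** *Every threshold function of $n$ variables is computed by a depth-two circuit of $n^{O(1)}$ threshold gates, whose weights are integers of either sign and of absolute value $n^{O(1)}$.*

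The pseudo-complements of Berkowitz (1982) turn it into a monotone simulation on inputs with a fixed number of ones.

**Lemma 2.2.** *For every threshold function $g$ of at most $n$ variables and every integer $a$, some monotone majority circuit of depth $3$ and size $n^{O(1)}$ agrees with $g$ on all inputs with exactly $a$ ones.*

### 2.2 Protocols with Bounded Memory

Fix a nonconstant function $f$. Alice holds $x\in f^{-1}(1)$ and Bob holds $y\in f^{-1}(0)$. They share a *record*, which consists of a program counter and a list of facts. Each fact concerns $x$ alone or $y$ alone. The initial record has no facts.

At a nonterminal record, a designated player makes a *move*, which replaces the record by a new one. The move depends only on the record and on that player's input. New facts about the speaker's input must be true. Facts about the other player's input must follow from the old record. Facts may be forgotten.

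The reachable records and the possible moves form the *graph* of the protocol. A circuit *separates* a record if it accepts every $x\in f^{-1}(1)$ and rejects every $y\in f^{-1}(0)$ that is consistent with the record. The next lemma is the standard translation of Karchmer and Wigderson (1990), in the dag-like form of Razborov (1995).

**Lemma 2.3.** *Suppose that the graph has at most $M$ records and that its paths have at most $\tau$ moves. Suppose also that each terminal record is separated by a monotone majority circuit of depth at most $d_0$ and size at most $S_0$. Then $f$ has a monotone majority circuit of depth at most $\tau+d_0$ and size at most $M^2+MS_0$.*

Appendix A contains proofs of Lemmas 2.2 and 2.3.

## 3 Lower Bound for Addition

Our size–depth tradeoff is the following.

**Theorem 3.1.** *Let $d,N,S\ge1$ and $k\ge 8d+3$. If $U_{k,N}$ has a monotone majority circuit of depth at most $d$ and fan-in at most $S$, then*
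$$\ln(1+S)\ \ge\ N^{1/d}/40300 .$$
*The same holds for a distribution over such circuits that errs with probability at most $1/10$ on each input.*

For $k=8d+3$ and $d\ge 2$, the upper bound of Chen, Oliveira and Servedio shows that the logarithm of the optimal size is $O(N^{1/d}\log d+\log N)$. Theorem 3.1 is therefore nearly tight at all depths. It gives one half of Theorem 1.2.

**Corollary 3.2.** *For $n\le S\le\exp(n^{o(1)})$, we have $D(n,S)\ge(1-o(1))\log n/\log\log S$.*

*Proof.* Let $k=8\lceil\log n\rceil+3$ and $N=\lfloor n/k\rfloor$. Then $U_{k,N}$ is a monotone threshold function of at most $n$ variables. Suppose it has a circuit of size at most $S$ and depth $d\le\log n$; for larger $d$ there is nothing to prove. Theorem 3.1 gives
$$d\ \ge\ \frac{\log N}{\log\log S+O(1)}\ =\ \frac{\log n-O(\log\log n)}{\log\log S+O(1)}.\qquad\square$$

### 3.1 Hard Instances

An *instance* $P$ of *length* $L\ge2$ and *height* $k$ consists of a set of weighted variables and two nonempty sets $\mathcal Y,\mathcal N$ of assignments, called yes-inputs and no-inputs. The weight of an assignment is the total weight of its ones. We require that

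1. each weight belongs to $\{1,2,4,\dots,2^{L-2}\}$, and each value is used at most $k$ times;
2. the total weight of the variables is $2^L-1$;
3. every yes-input has weight $2^{L-1}$, and every no-input has weight $2^{L-1}-1$.

If $N\ge L-1$, then some restriction of $U_{k,N}$ equals $1$ on $\mathcal Y$ and $0$ on $\mathcal N$. To see this, place each variable of weight $2^i$ at a bit of significance $2^{i+N-L+1}$, and set the other bits to zero.

The *base instance* $P_0$ has three variables of weight $1$. Its yes-inputs are all assignments with two ones, and its no-inputs are all assignments with a single one. It has length $2$ and height $3$.

**Sections.** Given $P$, let $B=2^L$. A *section* consists of a copy of the variables of $P$, a control bit of weight $1$, and two pads. Each pad has one variable of each weight $1,2,\dots,2^{L-2}$. The total weight of a section is $(B-1)+1+2(B/2-1)=2B-2$.

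For $z\in\mathcal Y\cup\mathcal N$ and $e\in\{0,1\}$, let $\langle z,e\rangle$ assign $z$ to the copy, $e$ to the control bit, ones to the first pad and zeros to the second. Its weight is as follows.

| | $e=0$ | $e=1$ |
|---|---|---|
| $z\in\mathcal Y$ | $B-1$ | $B$ |
| $z\in\mathcal N$ | $B-2$ | $B-1$ |

We call the two kinds of assignments of weight $B-1$ *neutral*.

**The instance $P[s]$.** Take $s$ sections, multiply the weights in section $j$ by $B^{s-j}$, and append one final variable of weight $1$. A *prefix* $\pi$ assigns neutral values to the first $|\pi|\le s$ sections. We write $\mathbf 0$ or $\mathbf 1$ for the assignment that sets all remaining variables, including the final one, to that value. The yes-inputs and no-inputs of $P[s]$ are, respectively,
$$(\pi,\langle z,1\rangle,\mathbf 0)\ \text{ for } z\in\mathcal Y,\qquad\qquad(\pi,\langle z,0\rangle,\mathbf 1)\ \text{ for } z\in\mathcal N,$$
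where $\pi$ ranges over the prefixes with $|\pi|<s$.

**Proposition 3.3.** *$P[s]$ is an instance of length $sL+1$ and height $k+4$.*

*Proof.* Different sections use different powers of two, and the largest weight is $2^{sL-2}$. Within one power of two, the control bit, the pads and the final variable add at most four variables. The total weight is $(2B-2)\frac{B^s-1}{B-1}+1=2B^s-1$.

Let $\mu=B^{s-|\pi|-1}$ be the multiplier of the section that follows $\pi$. The prefix has weight $B^s-B\mu$, and the all-ones tail after that section has weight $2\mu-1$. A yes-input thus has weight $(B^s-B\mu)+B\mu=B^s$. A no-input has weight $(B^s-B\mu)+(B-2)\mu+(2\mu-1)=B^s-1$. $\square$

### 3.2 Analysis

A random function has *error at most $\varepsilon$* on an instance if it rejects each yes-input, and accepts each no-input, with probability at most $\varepsilon$.

Throughout, $\mathcal G$ is a class of monotone functions that is closed under restrictions and under renaming variables. A *random gate of fan-in $F$ over $\mathcal G$* is a random function
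$$f=[\,g_1+\dots+g_m\ge\theta\,],\qquad m\le F,\quad g_i\in\mathcal G,$$
where $m$, $\theta$ and the $g_i$ may all be random. We consider such a gate on the variables of $P[s]$, and set
$$\delta=\frac{2\ln(1+F)}{s}.$$

**Finding a stable prefix.** The set of *active* inputs of the gate at a prefix $\pi$ is
$$A(\pi)=\{\,i:\ g_i(\pi,\mathbf 0)=0\ \text{ and }\ g_i(\pi,\mathbf 1)=1\,\}.$$
By monotonicity, every other input is constant on the extensions of $\pi$. Also, $A(\pi\sigma)\subseteq A(\pi)$ for every neutral $\sigma$. Let $\rho(\pi,\sigma)$ be the fraction of $A(\pi)$ that lies outside $A(\pi\sigma)$, and set it to $0$ if $A(\pi)$ is empty.

**Lemma 3.4.** *There is a fixed prefix $\pi$ with $|\pi|<s$ such that $\mathbb E\,\rho(\pi,\sigma)\le\delta$ for every neutral $\sigma$.*

*Proof.* Let $\Phi(\pi)=\mathbb E\ln(1+|A(\pi)|)$, which lies in $[0,\ln(1+F)]$. For integers $u\ge1$ and $0\le u'\le u$,
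$$\ln\frac{1+u}{1+u'}\ \ge\ \frac{u-u'}{1+u}\ \ge\ \frac{u-u'}{2u}.$$
Hence $\Phi(\pi)-\Phi(\pi\sigma)\ge\frac12\mathbb E\,\rho(\pi,\sigma)$. If the lemma failed, we could extend the empty prefix $s$ times, lowering $\Phi$ by more than $\delta/2$ each time. The total decrease would exceed $\ln(1+F)$, which is impossible. $\square$

**Removing a gate.** The key point of the next lemma is that the bound $5\delta/2$ in part (a) does not involve $\varepsilon$.

**Lemma 3.5.** *Let $f$ be a random gate of fan-in $F$ over $\mathcal G$ with error at most $\varepsilon\le1/10$ on $P[s]$.*

*(a) There is a random $g\in\mathcal G$ that has one of the following two properties on $P$.*

- *It accepts each yes-input with probability at least $3/8$, and each no-input with probability at most $5\delta/2$.*
- *It rejects each no-input with probability at least $3/8$, and each yes-input with probability at most $5\delta/2$.*

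*(b) If $f$ is always an OR, or always an AND, then some random $g\in\mathcal G$ has error at most $\frac54\max\{\varepsilon,\delta\}$ on $P$.*

*Proof.* Fix $\pi$ as in Lemma 3.4. For each outcome of $f$, define
$$u=|A(\pi)|,\qquad \alpha=\theta-\sum_i g_i(\pi,\mathbf 0),\qquad \beta=\sum_i g_i(\pi,\mathbf 1)-\theta+1 .$$
Then $\alpha+\beta=u+1$. On an extension of $\pi$, the gate accepts exactly when at least $\alpha$ active inputs equal $1$. It rejects exactly when at least $\beta$ active inputs equal $0$.

Call the outcome *live* if $\alpha,\beta\ge1$. In that case $u\ge1$. Fix one yes-input and one no-input of $P[s]$ that extend $\pi$. An outcome that is correct on both is live, so
$$\Pr[\text{live}]\ge1-2\varepsilon\ge4/5 .$$

For a live outcome, choose $i\in A(\pi)$ uniformly and define
$$g^{\uparrow}(z)=g_i(\pi,\langle z,1\rangle,\mathbf 0),\qquad g^{\downarrow}(z)=g_i(\pi,\langle z,0\rangle,\mathbf 1).$$
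Both are restrictions of $g_i$, so they belong to $\mathcal G$. Over the choice of $i$, the following hold.

1. If $z\in\mathcal Y$ and $f$ is correct on $(\pi,\langle z,1\rangle,\mathbf 0)$, then $\Pr_i[g^\uparrow(z)=1]\ge\alpha/u$.
2. If $z\in\mathcal N$, then $\Pr_i[g^\uparrow(z)=1]\le\rho(\pi,\langle z,1\rangle)$.
3. If $z\in\mathcal N$ and $f$ is correct on $(\pi,\langle z,0\rangle,\mathbf 1)$, then $\Pr_i[g^\downarrow(z)=0]\ge\beta/u$.
4. If $z\in\mathcal Y$, then $\Pr_i[g^\downarrow(z)=0]\le\rho(\pi,\langle z,0\rangle)$.

Items 1 and 3 follow from the meaning of $\alpha$ and $\beta$. In items 2 and 4, the section assignment $\sigma$ is neutral, and the stated event implies $i\notin A(\pi\sigma)$.

For (a), every live outcome has $\alpha\ge u/2$ or $\beta\ge u/2$. So one of the events
$$E^\uparrow=\{\text{live and }\alpha\ge u/2\},\qquad E^\downarrow=\{\text{live and }\beta\ge u/2\}$$
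has probability at least $2/5$. Suppose it is $E^\uparrow$, and let $g$ be $g^\uparrow$ conditioned on $E^\uparrow$. After conditioning, $f$ errs on any fixed yes-input with probability at most $(1/10)/(2/5)=1/4$. By item 1, $g$ accepts each $z\in\mathcal Y$ with probability at least $\frac34\cdot\frac12=\frac38$. By item 2 and Lemma 3.4, it accepts each $z\in\mathcal N$ with probability at most $\delta/(2/5)$. If the likely event is $E^\downarrow$, then items 3 and 4 give the second property in the same way.

For (b), a live OR has $\alpha=1$ and hence $\beta=u$. Let $g$ be $g^\downarrow$ conditioned on the outcome being live. By item 3, its error on each $z\in\mathcal N$ is at most $\varepsilon/(4/5)$. By item 4 and Lemma 3.4, its error on each $z\in\mathcal Y$ is at most $\delta/(4/5)$. A live AND has $\beta=1$ and $\alpha=u$, and we use $g^\uparrow$ with items 1 and 2. $\square$

**Resetting the error.** Let $\mathcal C_d$ be the class of functions computed by monotone majority circuits of depth at most $d$ and fan-in at most $S$. It is closed under restrictions and renaming. For $d\ge1$, each of its members is a gate of fan-in $S$ over $\mathcal C_{d-1}$. From now on, let
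$$s=\lceil400\ln(1+S)\rceil .$$

**Lemma 3.6.** *Let $d\ge1$. If some random member of $\mathcal C_d$ has error at most $1/10$ on $(P[49])[s]$, then some random member of $\mathcal C_{d-1}$ has error at most $1/10$ on $P$.*

*Proof.* Apply Lemma 3.5(a) with $\mathcal G=\mathcal C_{d-1}$ and $F=S$, so that $5\delta/2\le1/80$. This gives a random $g\in\mathcal C_{d-1}$ on the variables of $P[49]$. If $g$ has the first property, take the OR of six independent copies. Otherwise, take their AND. The resulting gate has error at most
$$\max\{(5/8)^6,\ 6/80\}\le0.08$$
on $P[49]$.

Now apply Lemma 3.5(b) to this gate, again with $\mathcal G=\mathcal C_{d-1}$. Here $F=6$ and there are $49$ sections, so $\delta=2\ln7/49<0.08$. We obtain a random member of $\mathcal C_{d-1}$ with error at most $\frac54\cdot0.08=1/10$ on $P$. $\square$

**Putting it all together.** Define $P_j=(P_{j-1}[49])[s]$ for $j\ge1$. By Proposition 3.3, $P_d$ has height $8d+3$ and length at most $2(50(s+1))^d$.

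Suppose that $N\ge2(50(s+1))^d$. Restricting the given circuit, or distribution over circuits, yields a random member of $\mathcal C_d$ with error at most $1/10$ on $P_d$. Applying Lemma 3.6 $d$ times yields a random variable or constant with error at most $1/10$ on $P_0$.

However, each variable has average value $2/3$ on the yes-inputs of $P_0$ and $1/3$ on its no-inputs, and a constant has the same average on both. The two average acceptance probabilities thus differ by at most $1/3$. Error $1/10$ would require a difference of at least $4/5$, a contradiction.

Therefore $N<2(50(s+1))^d$, and
$$N^{1/d}<100(s+1)\le100\,\big(400\ln(1+S)+2\big)\le40300\ln(1+S),$$
where the last step uses $2\le3\ln2$. This proves Theorem 3.1. $\square$

## 4 A Matching Construction

Let $f(z)=[\,w\cdot z\ge T\,]$ be nonconstant. After deleting variables of weight zero and sorting, we may assume $w_1\ge\dots\ge w_n>0$. For $0\le p\le n$, define the *count* and the *gap* at position $p$ by
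$$c_p(z)=z_1+\dots+z_p,\qquad G_p=c_p(y)-c_p(x).$$
In particular, $G_0=0$. The protocol stops when the counts in its record certify one of two outcomes.

- A *descent* is a pair of positions $p<q$ with $G_p>G_q$.
- A *fork* is a position $l$ with $G_l=0$ such that either $l=n$ or $G_{l+1}\ge1$.

Algorithm 1 gives the protocol. It has integer parameters $K\ge3$, $b\ge2$ and $t\ge1$. In a phase with gap $H$, the *label* of an input $z$ at position $p$ is
$$\operatorname{lab}_p(z)=\left\lfloor\frac{(K-1)\,c_p(z)}{H}\right\rfloor\bmod K .$$
The *grid* of an interval $[p,q]$ consists of $q$ and the points $p+i\lceil(q-p)/b\rceil<q$ for $i\ge0$. It has at most $b+1$ points.

---

**Algorithm 1** ForkSearch

**Start.** Alice announces $c_n(x)$ and Bob announces $c_n(y)$. If $G_n<0$, stop with the descent $(0,n)$. If $G_n=0$, stop with the fork $n$. Otherwise run Phase$(0,n)$.

**Phase$(l,r)$.** The record holds $l<r$ and both players' counts at $l$ and $r$. These satisfy $G_l=0$ and $H:=G_r\ge1$. All other facts are forgotten.

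1. If $r=l+1$, stop with the fork $l$.
2. Set $[p,q]\leftarrow[l,r]$. Alice announces her labels on the grid of $[p,q]$.
3. Repeat $t$ times, with the players alternating and Bob going first:
   - The speaker finds the first grid point $q'$ at which the two players' labels differ, and the preceding grid point $p'$.
   - In a single move, the speaker sets $[p,q]\leftarrow[p',q']$ and announces their own labels on the new grid. All older labels are forgotten, except the other player's labels at $p'$ and $q'$.
4. Alice announces her counts at $p$ and $q$. Then Bob announces his.
5. If $G_j<0$ for some $j\in\{p,q\}$, stop with the descent $(l,j)$. Otherwise, if $G_j>H$ for some $j\in\{p,q\}$, stop with the descent $(j,r)$.
6. If $G_p=0$, run Phase$(p,q)$. Otherwise run Phase$(l,p)$.

---

Steps 1, 5 and 6 depend only on public data, so they need no moves of their own. A phase therefore takes at most $t+3$ moves. The resulting circuits have the following parameters.

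**Theorem 4.1.** *There is an absolute constant $c_0$ such that the following holds for all integers $n\ge2$, $K\ge3$, $b\ge2$ and $1\le t\le n$. Every monotone threshold function of $n$ variables has a monotone majority circuit of size at most $n^{c_0}K^{2b+6}$ and depth at most*
$$(t+3)\left(\frac{\log n}{t\log b}+\frac{\log n}{\log(K-1)}+2\right)+7 .$$

This gives the other half of Theorem 1.2, with $c=2c_0$.

**Corollary 4.2.** *For $n^{2c_0}\le S\le\exp(n^{o(1)})$, we have $D(n,S)\le(1+o(1))\log n/\log\log S$.*

*Proof.* Let $\lambda=\log\log S$ and $R=\log n/\lambda$. Both tend to infinity. Choose
$$K=2^{\lceil\lambda^2\rceil},\qquad b=\left\lfloor\frac{\log S}{8\log K}\right\rfloor,\qquad t=\left\lceil\sqrt{\min\{\lambda,R\}}\right\rceil .$$
For large $n$ we have $b\ge3$. Hence $K^{2b+6}\le K^{4b}\le\sqrt S$, and the size is at most $S$. Since $\log b=\lambda-O(\log\lambda)$, the depth is at most
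$$R\left(1+O\Big(\frac1t+\frac{\log\lambda}{\lambda}+\frac t\lambda+\frac tR\Big)\right)=(1+o(1))R.\qquad\square$$

### 4.1 Analysis

We now prove Theorem 4.1 by verifying the hypotheses of Lemma 2.3.

**Properties of the labels.** At every position $p$, the following hold.

- (L1) If $G_p=0$, the two labels agree.
- (L2) If $G_p=H$, the two labels differ.
- (L3) If $0\le G_p\le H$ and the labels agree, then $G_p<H/(K-1)$.

Property (L1) is immediate. For (L2), the two floors differ by exactly $K-1$, which is nonzero modulo $K$. For (L3), the floors differ by an integer between $0$ and $K-1$. They are congruent modulo $K$, so they are equal. This forces $(K-1)G_p/H<1$.

**Correctness of a phase.** During steps 2 and 3, the labels agree at $p$ and differ at $q$. This holds initially by (L1) and (L2). It guarantees that $p'$ and $q'$ exist, and it is preserved by their choice. The speaker can find them because the record contains the other player's labels on the current grid. After step 3,
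$$q-p\le\lceil(r-l)/b^t\rceil .$$

The descents in step 5 are valid because $G_l=0$ and $G_r=H$. If the protocol reaches step 6, then $G_p$ and $G_q$ lie in $[0,H]$, and there are two cases.

- If $G_p=0$, then $G_q\ge1$ by (L1), so Phase$(p,q)$ has valid inputs. The interval length drops to at most $\lceil(r-l)/b^t\rceil$, and the gap does not increase.
- If $G_p\ge1$, then $l<p$, so Phase$(l,p)$ has valid inputs. By (L3), the gap drops by a factor of more than $K-1$. The interval length does not increase.

**Bounding the number of moves.** Every reachable record is consistent with some pair $(x,y)$. The two cases above thus apply along every path in the graph of the protocol.

Initially, the length and the gap are both at most $n$. The gap is always at least $1$, and the protocol stops when the length reaches $1$. So the first case occurs at most $\lceil\log n/(t\log b)\rceil$ times, and the second at most $\log n/\log(K-1)$ times. At most one further phase ends in step 5. Including the two initial moves, every path has at most
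$$\tau=2+(t+3)\left(\frac{\log n}{t\log b}+\frac{\log n}{\log(K-1)}+2\right)$$
moves.

**Bounding the number of records.** A record contains a constant number of integers of size $O(n)$, including the program counter, and at most $b+3$ labels. Hence $M\le n^{O(1)}K^{b+3}$.

**Separating a descent.** The inequality $G_p>G_q$ says that
$$c_q(x)-c_p(x)>c_q(y)-c_p(y).$$
The record fixes the value $a$ of the left side. The single gate $[\,z_{p+1}+\dots+z_q\ge a\,]$ therefore separates the record.

**Separating a fork.** At a fork $l$, the record fixes a common value $a=c_l(x)=c_l(y)$. If $l=n$, we apply Lemma 2.2 to $f$ and are done.

Otherwise $G_{l+1}\ge1$ forces $x_{l+1}=0$ and $y_{l+1}=1$. Let $\omega=w_{l+1}$ and define
$$v(z)=\sum_{i\ge l+2}\left\lfloor\frac{n\,w_i}{\omega}\right\rfloor z_i,\qquad h(z)=\sum_{i\le l}w_iz_i+\frac\omega n\,v(z).$$
Since the weights are sorted, each coefficient of $v$ lies in $\{0,\dots,n\}$. Rounding loses at most $\omega/n$ per variable, so
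$$w\cdot z-\omega z_{l+1}-\omega\ \le\ h(z)\ \le\ w\cdot z-\omega z_{l+1}.$$
It follows that $h(x)\ge T-\omega$ and $h(y)\le w\cdot y-\omega<T-\omega$. The record is thus separated by
$$[\,h(z)\ge T-\omega\,]\ =\ \bigvee_{j=0}^{n^2}\left([\,v(z)\ge j\,]\ \wedge\ \Big[\sum_{i\le l}w_iz_i\ge T-\omega-\frac{j\omega}{n}\Big]\right).$$

In each term, the first condition is one gate of fan-in at most $n^2$. The second is a threshold function of $z_1,\dots,z_l$. Every input consistent with the record has exactly $a$ ones among these variables, so we may replace this function by the circuit of Lemma 2.2. The result has depth at most $5$ and size $n^{O(1)}$.

**Putting it all together.** Lemma 2.3 applies with $d_0=5$ and $S_0=n^{O(1)}$. It gives depth at most $\tau+5$ and size at most $M^2+MS_0\le n^{O(1)}K^{2b+6}$. This proves Theorem 4.1. Corollaries 3.2 and 4.2 together prove Theorem 1.2. $\square$

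## 5 Conclusions and Discussion

We showed that simulating a monotone weighted threshold gate by a monotone majority circuit of size $S$ takes depth $(1+o(1))\log n/\log\log S$ in the worst case. This holds for all $S$ from a fixed polynomial up to $\exp(n^{o(1)})$. With negations, depth two and polynomial size suffice, so the result measures the cost of monotonicity for this task up to lower-order terms.

Some finer questions remain. Our tradeoff uses $8d+3$ summands, whereas the constant-depth bound of Chen, Oliveira and Servedio uses only $d$. It would be interesting to obtain an absolute constant in the exponent with $d$ summands, and to remove the factor $\log d$ between the upper and lower bounds for addition. We also do not know whether the leading constant $1$ can be attained using only AND and OR gates.

## Appendix A. Proofs of the Standard Lemmas

*Proof of Lemma 2.2.* Start with the circuit of Theorem 2.1. If the top gate gives a negative weight to a bottom gate, replace that bottom gate by its complement and adjust the top threshold. The complement is again a threshold gate with small weights. In the same way, remove negative weights from the bottom gates by using the literals $\neg z_i$. Finally, replace each weight by parallel wires.

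This gives a monotone majority circuit of depth two and polynomial size over the literals. On inputs with exactly $a$ ones,
$$\neg z_i=\Big[\sum_{j\ne i}z_j\ge a\Big].$$
Substituting these gates for the negated literals adds one layer. $\square$

*Proof of Lemma 2.3.* We build a separating gate for each record, working backward from the terminal records.

At a record where Alice moves, take the OR of the gates of its successors. Every consistent $x$ is consistent with the successor that Alice chooses on $x$, so the OR accepts it. Every consistent $y$ is consistent with all the successors, so the OR rejects it. At a record where Bob moves, take the AND of the gates of its successors. The argument is symmetric.

Each nonterminal record contributes at most $M$ wires, and each move contributes one layer. The initial record has no facts, so its gate computes $f$. $\square$
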